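\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\HH}{\mathbf{H}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\cj}[2]{{}^{#1}#2}

\begin{document}

\title{Realisation and flatness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homomorphism from a closed surface group to the mapping class group of a closed surface is realised by smooth diffeomorphisms as soon as it sends one nonseparating simple closed curve to a pseudo-Anosov class. Equivalently, the associated surface bundle is flat. We deduce that the Atiyah--Kodaira bundles and all atoroidal surface bundles over surfaces are flat. We also show that an arbitrary surface bundle over a surface becomes flat after adding two trivial handles to its base.
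\end{abstract}

\maketitle

\section{Introduction}

The \emph{Nielsen Realisation Problem}, in its general form, asks which groups of mapping classes come from group actions. Let $S$ be a closed oriented surface of genus at least $2$, and let $\Diff(S)$ be its group of orientation preserving $C^\infty$ diffeomorphisms. A homomorphism to the mapping class group $\Map(S)$ is \emph{realised} if it lifts to $\Diff(S)$. The classical case is the following.

\begin{theorem}[\cite{Ker}]\label{thm:ker}
Every finite subgroup of $\Map(S)$ is realised.
\end{theorem}

Hensel, Osajda and Przytycki \cite{HOP} gave a combinatorial proof for punctured surfaces, which starts from the minimal position of a pair of arcs.

Among infinite groups, $\Map(S)$ itself is not realised \cite{Mor,Mar}, while free groups obviously are. The next case is the fundamental group of a closed oriented surface $B$. A homomorphism $\rho\colon\pi_1(B)\to\Map(S)$ is the monodromy of a unique $S$--bundle over $B$ \cite{EE}. It is realised exactly when this bundle is \emph{flat}, that is, has a smooth foliation complementary to the fibres.

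\begin{question}[see \cite{BCS,MT}]\label{q}
Is every surface bundle over a surface flat?
\end{question}

Two results point in opposite directions. By \emph{adding a trivial handle} we mean replacing $B$ with its connected sum with a torus, and composing $\rho$ with the pinching map.

\begin{theorem}[\cite{KM}]\label{thm:KM}
Every surface bundle over a surface becomes flat after adding sufficiently many trivial handles.
\end{theorem}

\begin{theorem}[\cite{BCS}]\label{thm:BCS}
For $k\geq3$, the $k$--fold Atiyah--Kodaira bundle has no flat connection invariant under its deck transformation of order $k$.
\end{theorem}

Theorem~\ref{thm:KM} comes from the perfectness of the identity component $\Diff_0(S)$. This argument gives no bound on the number of handles, since commutator length on $\Diff_0(S)$ is unbounded \cite{BHW}.

In this article we answer Question~\ref{q} affirmatively under a hypothesis on a single curve in the base.

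\begin{mainthm}\label{thm:A}
Let $\rho\colon\pi_1(B)\to\Map(S)$ be a homomorphism. Suppose that some nonseparating simple closed curve on $B$ has pseudo-Anosov image. Then $\rho$ is realised.
\end{mainthm}

There is no assumption on the genus of $B$ or on the kernel of $\rho$, and we do not pass to a cover. The hypothesis holds in the following cases.

\begin{maincor}\label{cor:B}
The Atiyah--Kodaira bundles \cite{At,Kod} are flat. So is every atoroidal surface bundle over a surface.
\end{maincor}

Thus the obstruction of Theorem~\ref{thm:BCS} disappears once the symmetry is dropped. Atoroidal bundles were first constructed by Kent and Leininger \cite{KL}.

For arbitrary bundles we obtain a uniform version of Theorem~\ref{thm:KM}.

\begin{mainthm}\label{thm:C}
Every $S$--bundle over $B$ becomes flat after adding two trivial handles. One handle suffices if the monodromy group contains a pseudo-Anosov class.
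\end{mainthm}

We do not settle Question~\ref{q} in full. It remains open for bundles in which no nonseparating simple closed curve has pseudo-Anosov monodromy.

\medskip

Our method is to represent the generators of $\pi_1(B)$ by diffeomorphisms and then to remove the \emph{error}, the value of the relator. Since the minimal position of two curves is unique, we can make the error preserve any given curve. We take a long curve close to the stable lamination of the pseudo-Anosov class. Twisting the base along the given curve then contracts the error until it is $C^0$--small. Finally we move it into tiny discs, and cancel it there using leaves of genus two.

The first step is modelled on framed local systems \cite{FG}. The last one is the filling of holes in foliations, as in \cite{Th,Mei}, and relies on the commutator estimate of \cite{BIP}.

\subsection*{Organisation}
In Section~\ref{sec:absorb} we show how to remove small errors. Section~\ref{sec:min} produces errors that preserve a curve, and Section~\ref{sec:contr} makes them small. In Section~\ref{sec:model} we construct a representative of the pseudo-Anosov class that is suited to all of these steps at once. Theorem~\ref{thm:A} is proved in Section~\ref{sec:real}. Corollary~\ref{cor:B} and Theorem~\ref{thm:C} are proved in Section~\ref{sec:appl}.

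\section{Absorbing errors}\label{sec:absorb}

This section contains two criteria. Proposition~\ref{prop:small} moves a small error into a union of discs, and Proposition~\ref{prop:chord} removes it from there.

We fix a hyperbolic metric on $S$ and write $\cj{x}{y}=xyx^{-1}$. A diffeomorphism is \emph{$\eps$--small} if it moves each point by less than $\eps$.

Suppose that $B$ has genus at least $2$. Split it into a one-holed torus, whose fundamental group has basis $a,b$, and a surface $B_1$ with boundary $w=(ba)^{-1}ab$. A system of arcs cutting $B_1$ into a polygon determines a dual basis of $\pi_1(B_1)$. We call its elements \emph{auxiliary generators}. The complement of a disc in $B$ is then a thickened rose with one petal for each generator. The half-edges of the auxiliary petals are consecutive in the cyclic order.

\begin{defin}
A \emph{system} is a choice of diffeomorphisms representing the images under $\rho$ of all the generators. We denote the representatives for $a,b$ by $A,s$, and the resulting representative for $w$ by $g$. The \emph{error} of the system is
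$$e=sAg(As)^{-1}\in\Diff_0(S).$$
The \emph{orbit graph} has vertex set $S$ and an edge from $x$ to $\gamma(x)$ for each of the chosen diffeomorphisms $\gamma$. It inherits a ribbon structure from the rose, so its finite connected subgraphs have a genus.
\end{defin}

A system with trivial error realises $\rho$. We will use three moves, in which $v,x\in\Diff_0(S)$. None of them changes the auxiliary generators.
\begin{enumerate}[(1)]
\item Replace $b$ by $ab$ and $s$ by $As$. The error becomes $\cj{A}{e}$.
\item Replace $s$ by $vs$. The error becomes $v\cdot e\cdot\cj{A}{v^{-1}}$.
\item Replace $A$ by $xA$. The error becomes $\cj{s}{x}\cdot e\cdot x^{-1}$.
\end{enumerate}

A \emph{trap} for $A$ is a finite union $W$ of open discs with disjoint closed discs as closures, such that $A(\overline W)\subset W$ and $A$ induces a permutation of the components.

\begin{prop}\label{prop:small}
Let $W$ be a trap for $A$, let $W'\subset W$ be compact, and let $V\supset\overline W$ be an open set with
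\begin{equation}\label{eq:cover}
S=V\cup A^{-1}V\cup A^{-2}V.
\end{equation}
For each $\eta>0$ there is $\eps>0$ with the following property. Consider any system containing $A$, with $s(V)\subset W'$ and with $\eps$--small error. Then moves (2) and (3) replace $A,s$ by $P,s'$, where $PA^{-1}$ is $\eta$--small, $W$ is a trap for $P$, $s'(V)\subset W$, and the error is supported in $W$.
\end{prop}

The point is that $\eps$ does not depend on $s$ or on the auxiliary generators.

\begin{proof}
Choose compact sets $K_j\subset A^{-j}V$, $j=0,1,2$, whose interiors cover $S$. We use the fragmentation lemma with $C^0$ control (\cite{EK}, together with relative smoothing of surface homeomorphisms \cite{Mun}). It gives $e=e_2e_1e_0$, where $e_j$ is a diffeomorphism supported in $K_j$, as small as we like provided that $\eps$ is small.

Move (2) with $v=e_2^{-1}$ changes the error to $xe_0$, where $x=e_1\cdot\cj{e_0A}{e_2}$. This $x$ is small and supported in $A^{-1}V$. Move (2) with $v=x^{-1}$ then changes the error to $u=e_0\cdot\cj{A}{x}$, which is small and supported in $V$. The new $s'$ differs from $s$ by a small diffeomorphism on the left, so $s'(V)\subset W$. Finally, move (3) with $P=uA$ changes the error to $\cj{s'}{u}$, which is supported in $s'(V)$.
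\end{proof}

\begin{defin}
A \emph{chord} at a component $D$ of a trap $W$ is a path in the orbit graph joining two distinct points of $D$, whose other vertices lie outside $\overline W$. We require that it has no $s$--edges, and that its first and last edges are auxiliary.
\end{defin}

\begin{prop}\label{prop:chord}
Suppose that $W$ is a trap for $A$, that $s(W)\subset W$, and that the error is supported in $W$. If there is a chord at each component of $W$, then $\rho$ is realised.
\end{prop}

The proof uses the following lemma.

\begin{lemma}\label{lem:tube}
Suppose that the error is supported in the interiors of disjoint closed discs $D_i$. Suppose that each $D_i$ contains a vertex of a finite connected subgraph $\Theta_i$ of the orbit graph, of genus at least $2$, such that
\begin{enumerate}[(i)]
\item each closed path in $\Theta_i$ at this vertex acts as the identity on $D_i$, and
\item the discs obtained by transporting the $D_i$ to the vertices of the $\Theta_i$ are pairwise disjoint.
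\end{enumerate}
Then $\rho$ is realised.
\end{lemma}

\begin{proof}
The system defines a flat bundle over the complement of a small disc $\Delta\subset B$ next to the vertex of the rose, with holonomy $e$ around $\partial\Delta$. Filling in $\Delta\times S$ gives the bundle $E$ with monodromy $\rho$. The foliation extends to all of $E$ except for the sets $\Delta\times D_i$.

Thicken $\Theta_i$ to a surface and join it to $\Delta$ by a band at the given vertex. We obtain a surface $\Sigma_i$ immersed in $B$. By (i) and (ii), the translates of $D_i$ sweep out a disc bundle over $\Sigma_i$, and these bundles are disjointly embedded in $E$. The foliation is a product near $\Sigma_i\times\partial D_i$. Its holonomy is $e|_{D_i}$ around one component of $\partial\Sigma_i$ and trivial around the others.

The group of compactly supported diffeomorphisms of an open disc is contractible \cite{Sm}, and each of its elements is a product of two commutators \cite[Thm~1.18]{BIP}. Since $\Sigma_i$ has genus at least $2$, the foliation near the boundary of our disc bundle extends to a flat structure on the whole disc bundle. Inserting these flat structures makes $E$ flat.
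\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chord}]
If we move the starting point of a chord slightly and follow the same word, we obtain another chord. Hence at each component $D$ we can choose five chords, from $x_i$ to $y_i$ for $i=0,\dots,4$, so that all the chosen chords lie in distinct orbits of the countable group generated by the system. They are then disjoint. By passing to shorter paths we can assume that they are embedded.

We now replace $A$ by $xA$ with $x$ supported in $W$. This keeps the error supported in $W$. It does not affect the chords, since their $A$--edges end outside $W$. First choose $x$ so that the first return map to each component is conjugate to a linear contraction. Then conjugate the resulting map by a diffeomorphism supported in $W$, which is again a change of the allowed form. Such a conjugation can send any finite set of points of a component to any other, with arbitrary orientation preserving germs.

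We can thus arrange the following for every $D$. The attracting point in $D$ is $x_0$, and there is an orbit segment whose successive visits to $D$ are
$$y_0,\ x_1,\ x_2,\ y_1,\ y_2,\ x_3,\ x_4,\ y_3,\ y_4.$$
The segments for distinct $D$ are disjoint. For $i=1,\dots,4$, the segment and the chord induce the same germ from $x_i$ to $y_i$.

Let $\Theta_D$ be the union of this segment and the five chords. Its closed paths induce trivial germs. Since the auxiliary half-edges are consecutive, all the chords are attached on the same side of the segment. The two interlaced pairs of chords therefore give $\Theta_D$ genus $2$. Thus a sufficiently small disc around $x_0$ satisfies conditions (i) and (ii) of Lemma~\ref{lem:tube}.

Repeating move (1) shrinks the support of the error into these discs. It does not change the graphs $\Theta_D$, which have no $s$--edges. Hence Lemma~\ref{lem:tube} applies.
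\end{proof}

\section{Minimal position}\label{sec:min}

Here we choose the auxiliary generators so that $g$ carries a given curve to a prescribed position, with uniform control in the universal cover (Proposition~\ref{prop:tight}). Curves are essential, simple and closed. For background on laminations and train tracks see \cite{CB,PH}.

A family of diffeomorphisms is \emph{bounded} if its members have lifts to $\HH$ at uniformly bounded distance from lifts of finitely many fixed diffeomorphisms. Products and inverses of bounded families are bounded. A curve is \emph{$K$--straight} if each subarc of each of its lifts lies within distance $K$ of the geodesic segment with the same endpoints. Bounded families take $K$--straight curves to $K'$--straight curves, for some $K'$. The \emph{cells} of a pair of curves in minimal position are the components of their complement.

Let $\lambda$ be a minimal filling geodesic lamination. An \emph{extension} of $\lambda$ is a geodesic lamination containing $\lambda$. It is obtained by adding diagonals to the complementary ideal polygons, so there are only finitely many extensions. We say that a curve is \emph{close to $\lambda$} if its geodesic representative is sufficiently close to an extension of $\lambda$ in the Hausdorff metric.

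\begin{lemma}\label{lem:match}
Fix distinct minimal filling laminations $\lambda_1,\lambda_2$, a class $y\in\Map(S)$, and $K>0$. Let $C_1,C_2$ be geodesic curves close to $\lambda_1,\lambda_2$. Let $X_1,X_2$ be $K$--straight curves in minimal position, in the classes $yC_1,yC_2$. Then $y$ has a representative taking $C_1,C_2$ to $X_1,X_2$. The set of all such representatives, for all such curves, is bounded.
\end{lemma}

\begin{proof}
The first assertion is the uniqueness of minimal position \cite[Lem~2.9]{FM}. Let $f$ be such a representative, and let $\hat y$ be a fixed representative of $y$. Choose lifts of $f$ and $\hat y$ that agree at infinity.

Extensions of $\lambda_1$ and $\lambda_2$ have no common leaf, and $\lambda_1\cup\lambda_2$ cuts $S$ into discs of bounded diameter. Hence the angles between $C_1$ and $C_2$ are uniformly bounded below, and their cells lift to discs of uniformly bounded diameter. Let $z$ be an intersection point of lifts $\ell_1,\ell_2$ of $C_1,C_2$. Then $f(z)$ is uniformly close to both $\hat y(\ell_1)$ and $\hat y(\ell_2)$. By the angle bound it is uniformly close to $\hat y(z)$. Thus $f$ is uniformly close to $\hat y$ at the vertices of each cell. By straightness the same holds on its sides, and hence on the whole cell.
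\end{proof}

In particular, we may modify the representative arbitrarily inside the cells without leaving the bounded family.

\begin{prop}\label{prop:tight}
Let $\lambda_0$ be a minimal filling lamination with $\rho(w)\lambda_0\neq\lambda_0$. Then there is a choice of auxiliary generators with the following property. For each geodesic curve $C$ close to $\lambda_0$, they have representatives in a fixed bounded family for which $g(C)$ is geodesic.
\end{prop}

\begin{proof}
Let $H<\pi_1(B_1)$ be the stabiliser of $\lambda_0$. Cut $B_1$ into a polygon along loops based at a point of $\partial B_1$. One side of the polygon is $w\notin H$. If some side lies in $H$, then some side $z\in H$ is adjacent to a side $z'\notin H$. Cut off the triangle spanned by $z,z'$ and reglue it along the partner of $z$. This replaces $z$ by a product of $z^{\pm1}$ and $z'^{\pm1}$, which is not in $H$. We can therefore assume that no side lies in $H$.

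Lift the polygon to the universal cover of $B_1$. Its consecutive vertices are $w_0o,\dots,w_mo$, where $o$ is a lift of the base point, $w_0=1$ and $w_m=w$. The side pairings form the dual basis, and we take them as the auxiliary generators.

Let $C_j$ be the geodesic in the class $\rho(w_j)C$. Consecutive curves $C_{j-1},C_j$ are close to distinct laminations. Suppose that a generator takes the side with vertices numbered $j-1,j$ to the side with vertices numbered $k,k-1$. By Lemma~\ref{lem:match} we can represent it by a diffeomorphism taking $C_{j-1},C_j$ to $C_k,C_{k-1}$. The element $w$ is the product of the side pairings along the vertex cycle leading from $w_0o$ to $w_mo$. Hence $g(C_0)=C_m$.
\end{proof}

\section{Contraction}\label{sec:contr}

We now show that a bounded error preserving a suitable curve becomes small under move (1).

\begin{defin}
Let $N$ be a fibred neighbourhood of a train track $\tau$, foliated by ties, whose complement $U$ is a union of polygons with at least three cusps each. Give the branches of $\tau$ lengths. We call $(A,N)$ a \emph{contracting pair} if $A\in\Diff(S)$ satisfies the following.
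\begin{enumerate}[(i)]
\item $A^{-1}$ maps $N$ into its interior, sends ties into ties, and stretches lengths along $\tau$ by a factor bounded below by a constant greater than $1$.
\item $\bigcap_{j\geq0}A^j(\overline U)$ consists of one point in each component of $U$. These points are the \emph{sinks}.
\end{enumerate}
\end{defin}

Let $\varphi$ be a pseudo-Anosov class. We denote by $\lambda$ the attracting lamination of $\varphi^{-1}$, and by $\lambda^*$ that of $\varphi$. If $\nu$ is a curve, or a lamination containing a minimal filling lamination other than $\lambda^*$, then all Hausdorff limits of $\varphi^{-n}\nu$, as $n\to\infty$, are extensions of $\lambda$. We need the following standard facts.

\begin{lemma}\label{lem:track}
Let $\lambda^+$ be a $\varphi$--invariant extension of $\lambda$. There is a contracting pair $(A,N)$, where $A$ represents $\varphi$ and $N$ is an arbitrarily thin neighbourhood of $\lambda^+$, with ties transverse to $\lambda^+$. Every train track carrying $\lambda^+$ carries $\varphi^{-k}\tau$ for all large $k$.
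\end{lemma}

\begin{proof}
For $\lambda^+=\lambda$, take the invariant train track of $\varphi^{-1}$ with its Perron--Frobenius lengths \cite{PP,BH}. Each diagonal in $\lambda^+$ adds one branch. The map $\varphi^{-1}$ permutes these branches and prolongs them at both ends, so (i) persists. We are free to redefine $A$ inside the discs $A^{-1}U$, which gives (ii).

The track $\varphi^{-k}\tau$ is obtained by unzipping $\tau$ along $\lambda^+$, by an amount that tends to infinity at every cusp. So it can be drawn arbitrarily $C^1$--close to $\lambda^+$. This gives the last assertion, and replacing $\tau$ by $\varphi^{-k}\tau$ makes $N$ thin.
\end{proof}

A curve $T_0$ is \emph{$\eps_0$--dense} if it meets $N$ in arcs transverse to the ties, and cuts each tie into segments shorter than $\eps_0$. It may also cross $U$ from cusp to cusp. A curve is \emph{$n$--adapted} to $T_0$ if it is obtained from $A^{-n}T_0$ by an isotopy supported in $A^{-n}U$.

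\begin{prop}\label{prop:contr}
Let $(A,N)$ be a contracting pair and let $\eps>0$. There are $\eps_0>0$ and $j\geq0$ such that the following holds for each $\eps_0$--dense curve $T_0$, each $K$, each bounded family $\mathcal B\subset\Diff_0(S)$, and all sufficiently large $n$. If $f\in\mathcal B$ takes a curve $n$--adapted to $T_0$ to a $K$--straight curve $n$--adapted to $T_0$, then $A^{n+j}fA^{-n-j}$ is $\eps$--small.
\end{prop}

\begin{proof}
Let $U^+\subset A^{-1}U$ be a union of closed discs containing $\overline U$ in its interior. Choose $j$ so that the components of $A^jU^+$ are tiny. A diffeomorphism that is very small outside tiny discs is small everywhere. So, by uniform continuity of $A^j$, it suffices to show that $A^nfA^{-n}$ is $\eps_1$--small outside $U^+$, for a prescribed $\eps_1>0$.

For small $\eps_0$, each point $x\notin U^+$ lies in a closed rectangle $R\subset N$ of diameter less than $\eps_1$, bounded by two adjacent strands of $T_0$ and two ties. We can assume that $x$ is at a definite length from both ties, depending only on $T_0$.

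We pass to $\HH$. The lift of $f$ commuting with the deck group moves points by at most a constant $d$ depending only on $\mathcal B$. Put $x'=A^{-n}x$ and $R'=A^{-n}R$. The two long sides of $R'$ lie on lifts of the first curve, and also on the corresponding lifts $\ell_1,\ell_2$ of the second curve. Hence $f(x')$ lies in the closed strip between $\ell_1$ and $\ell_2$.

This strip consists of $R'$ and two outer parts, each bounded by an end tie of $R'$ and two rays. Train paths are uniform quasigeodesics. So the distance from $x'$ to the end ties tends to infinity with $n$. By $K$--straightness, so does its distance to the rays. Once these distances exceed $d$, we have $f(x')\in R'$. Thus $A^nfA^{-n}(x)\in R$.
\end{proof}

\section{The model diffeomorphism}\label{sec:model}

The error $sAg(As)^{-1}$ takes $AsX$ to $sAX'$ whenever $g(X)=X'$. Section~\ref{sec:min} provides such a $g$ if $X$ and $X'$ are in minimal position, and Section~\ref{sec:contr} applies if $AsX$ and $sAX'$ are adapted. In this section we choose $A$ and $s$ so that both conditions hold.

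Assume that $\varphi=\rho(a)$ is pseudo-Anosov, with laminations $\lambda,\lambda^*$ as above, and that $\psi=\rho(b)$ satisfies
\begin{equation}\label{eq:generic}
\psi^{-1}\lambda\notin\{\lambda,\lambda^*\}.
\end{equation}
This condition is unchanged if we replace $b$ by $ba^m$.

\begin{prop}\label{prop:model}
After replacing $b$ by some $ba^m$, there exist
\begin{itemize}
\item a contracting pair $(A,N)$ as in Lemma~\ref{lem:track}, for some $\lambda^+$,
\item a trap $W$ containing the sinks, and an open set $V\supset\overline W$ satisfying \eqref{eq:cover},
\item constants $k,K,\delta$, and a bounded family $\mathcal S$ of representatives of $\psi$ mapping $V$ into $A^{-k}U$,
\end{itemize}
with the following properties.
\begin{enumerate}[(i)]
\item For each $\eps_0$ there is an $\eps_0$--dense curve $T_0$ such that, for arbitrarily large $n$, there are $s\in\mathcal S$ and $K$--straight curves $X,X'$ in minimal position, disjoint from $\overline W$, with $AsX$ and $sAX'$ both $n$--adapted to $T_0$.
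\item Suppose that a cell of $X,X'$ is assigned to each component of $W$. Then we can rechoose $s,X,X'$ in (i) so that the assigned cells contain discs of radius $\delta$, one for each component, disjoint from each other and from $\overline W$. The cells containing the components of $W$ stay the same.
\end{enumerate}
\end{prop}

In (ii) we identify the cells of isotopic pairs using the uniqueness of minimal position.

\begin{proof}
\emph{Step 1. Choice of diagonals.} Choose $m_i\to\infty$ so that
$$F(\nu)=\lim_i\varphi^{-m_i}\psi^{-1}\nu$$
exists for every extension $\nu$ of $\lambda$. By \eqref{eq:generic}, $F(\nu)$ is again an extension of $\lambda$. The map $F$ preserves inclusions. Starting from $\lambda$, iterate the map $\nu\mapsto\bigcap_{j\in\mathbf Z}\varphi^jF(\nu)$. We obtain an increasing sequence, which stabilises at a $\varphi$--invariant extension $\lambda^+$. Put $\omega=F(\lambda^+)$. Then $\lambda^+\subset\omega$, and
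\begin{equation}\label{eq:transient}
\text{no diagonal in $\omega\setminus\lambda^+$ has its entire $\varphi$--orbit in $\omega$.}
\end{equation}

The lamination $\lambda$ is a Hausdorff limit of curves, and $F$ preserves this property. By induction $\lambda^+$ is contained in some $F^j(\lambda)$. Hence it is contained in an extension $\nu$ that is a Hausdorff limit of curves.

\medskip
\noindent\emph{Step 2. Two train tracks.} Let $(A_0,N)$ be given by Lemma~\ref{lem:track} for $\lambda^+$. A lamination containing $\lambda^+$ runs through $N$ transversely to the ties, and crosses $U$ along diagonals, from cusp to cusp. The same holds for all nearby laminations. Replace $b$ by $ba^{m_i}$ with $i$ large. Then
$$\mu=\psi^{-1}\lambda^+,\qquad \mu_0=\psi^{-1}\nu,\qquad \mu_1=\psi^{-1}\varphi^{-1}\nu,\qquad \mu_1'=\varphi^{-1}\mu_0$$
are all of this kind, and $\mu$ crosses $U$ only along diagonals of $\omega$. Both $\mu_0$ and $\mu_1$ are obtained from $\mu$ by adding diagonals.

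Each leaf of these laminations has an itinerary, consisting of branches of $\tau$ and diagonals. Zip together the leaf segments whose itineraries agree for $L$ steps in both directions. This turns $\mu,\mu_0,\mu_1$ into train tracks $\theta,\theta_0,\theta_1$. For large $L$, the complementary regions of $\theta$ correspond to those of $\mu$, and $\theta_0,\theta_1$ are obtained from $\theta$ by adding diagonals.

The map $A_0^{-1}$ takes the itineraries of $\mu_0$ to those of $\mu'_1$. Let $\theta_1'$ be obtained from $\mu_1'$ by the zipping that corresponds to $\theta_0$ under $A_0^{-1}$. Let $\theta'\subset\theta_1'$ be the subtrack corresponding to $\theta$.

For large $L$ we only zip leaves that are very close. So we can draw $\theta_1$ and $\theta_1'$ transverse to the ties and arbitrarily $C^1$--close to $\mu_1$ and $\mu_1'$. By \eqref{eq:generic} these two laminations have distinct minimal parts, and so they cross at angles bounded below. Hence we can assume that $\theta_1,\theta_1'$ are \emph{efficient}: they meet transversely in a finite set $R$ away from the switches, and lifts of their train paths cross at most once. This property persists under $C^1$--small perturbations. We can also assume that $R$ avoids the finitely many ties of period at most $2$.

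\medskip
\noindent\emph{Step 3. The map $A$.} We construct a contracting pair $(A,N)$ with $A(\theta')=\theta$. The track $A_0^{-1}(\theta\cap N)$ crosses the same ties, in the same order, as the corresponding part of $\theta'$. We therefore define $A^{-1}$ on $N$ by composing $A_0^{-1}$ with a diffeomorphism preserving each tie, so that it maps $\theta\cap N$ into $\theta'$. The rest of $\theta'$ consists of arcs crossing $A^{-1}U$ from cusp to cusp.

It remains to define $A^{-1}$ on $U$. In each component of $U$ choose a closed disc containing all the crossings between its diagonals, and meeting each diagonal in an arc. Let $U_0$ be the union of these discs. The points of $\theta\cup\theta'$ on $\partial U_0$ lie in small disjoint intervals around the ends of the diagonals. The class $\varphi$ permutes these intervals, preserving cyclic orders. For each interval $I$, it gives an order preserving bijection from $\theta'\cap I$ to $\theta\cap\varphi(I)$.

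By \eqref{eq:transient}, each orbit of intervals contains an $I$ for which these two sets are empty. On this $I$ we are free to choose a map to $\varphi(I)$ so as to close up the cycle. Hence the bijections extend to a diffeomorphism $r$ of $\partial U_0$ of finite order.

Identify the components of $\partial U_0$ with round circles so that $r$ is an isometry. An arc of $\theta\cap U_0$ crosses an arc of $\theta'\cap U_0$ at most once. So we can extend the identification over the discs in such a way that all these arcs are straight. Then $r$ extends to an isometry of $U_0$ taking $\theta'\cap U_0$ to $\theta\cap U_0$.

Define $A^{-1}$ on $U_0$ to be $r^{-1}$ followed by a dilation with factor slightly greater than $1$. After a small perturbation of $\theta_1'$, it maps $\theta\cap U_0$ into $\theta'$. The remaining annuli $U\setminus U_0$, and their intended images, are crossed by disjoint arcs of $\theta$ and $\theta'$ respectively. Extend $A^{-1}$ over the annuli so that it matches these arcs and moves concentric circles outwards. Now $(A,N)$ is a contracting pair, whose sinks are the centres of the discs.

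The sinks are the only periodic points in $U$. Hence, after a further small perturbation of the tracks, keeping $\theta'=A^{-1}\theta$, the sinks avoid $\theta_1\cup\theta_1'$ and $R$ contains no point of period at most $2$. We can then also arrange that
\begin{equation}\label{eq:R}
R\cap A(R)=\emptyset.
\end{equation}

Let $M$ be a thin closed fibred neighbourhood of $\theta$. Extend $M$ and $A^{-1}M$ to thin fibred neighbourhoods $M_1,M_1'$ of $\theta_1,\theta_1'$. We can assume that $M_1\cap M_1'$ is a union of small \emph{boxes} around the points of $R$, with product coordinates given by the two families of ties. By \eqref{eq:R}, the boxes are disjoint from their images under $A$. Put $V=S\setminus M$. If $x,Ax,A^2x\in M$, then $x$ and $Ax$ both lie in boxes, which is impossible. This proves \eqref{eq:cover}. Let $W$ be a trap consisting of small discs around the sinks, with closure disjoint from $M_1\cup M_1'$.

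\medskip
\noindent\emph{Step 4. The map $s$ and the curves.} The track $\psi\theta$ carries $\lambda^+$. By Lemma~\ref{lem:track}, for some $k$ there is a representative $s$ of $\psi$ such that $s^{-1}$ maps $A^{-k}N$ into the interior of $M$, sending ties into ties. Then $s(V)\subset A^{-k}U$.

A curve sufficiently close to $\nu$ passes through each branch of $\tau$ as many times as we like, and crosses $U$ only along diagonals of $\nu$. Spacing its strands evenly gives an $\eps_0$--dense curve $T_0$. Let $n\geq k$ be such that $\varphi^n\nu=\nu$, and consider the curves
$$X=s^{-1}A^{-n-1}T_0,\qquad X'=A^{-1}s^{-1}A^{-n}T_0.$$
The parts of these curves coming from $T_0\cap N$ lie in $M$ and $A^{-1}M$, transversely to the ties. The parts coming from $T_0\cap U$ can be isotoped within the corresponding images of $U$ without affecting adaptedness. We make them follow the cusps of $\theta,\theta'$ and the diagonals added in $\theta_1,\theta_1'$. Now $X\subset M_1$ and $X'\subset M'_1$ are transverse to the ties. In particular they are $K$--straight for a uniform $K$.

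We can put the strands of $X$ crossing a box in any prescribed parallel position. For a box in $M$, compose $s^{-1}$ with a diffeomorphism preserving the ties of $M$ and supported in $M$ near the box. For a box on an added diagonal, simply move the strands. In the same way we can prescribe the strands of $X'$ in a box, by modifying $s^{-1}$ near the image of the box under $A$. Since boxes are disjoint from their images, these modifications do not interfere. The resulting maps $s$ form a bounded family $\mathcal S$, and still send $V$ into $A^{-k}U$.

We make $X$ and $X'$ form a rectangular grid in each box. Since $\theta_1,\theta_1'$ are efficient, $X$ and $X'$ are then in minimal position. This proves (i). Each cell has a vertex, so it contains a rectangle of one of the grids. The spacing of the grids is at our disposal, and the number of assigned cells is fixed. So we can make all of them contain rectangles of a definite size. This proves (ii).
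\end{proof}

\section{Realisation for surface groups}\label{sec:real}

In this section we prove Theorem~\ref{thm:A}. The only missing ingredient is a supply of chords, which comes from the following lemma. We keep the notation of Proposition~\ref{prop:model}.

\begin{lemma}\label{lem:cross}
Let $\mathcal B$ be a bounded family of representatives of a class that does not fix $\lambda$. There is $\eta>0$ with the following property. Suppose that $PA^{-1}$ is $\eta$--small, that $\alpha\in\mathcal B$, and that $O$ is a disc of radius $\delta$ disjoint from $\overline W$. Then there are distinct $z,z'\in O$ and $l\geq0$ with $\alpha P^{-l}z=P^{-l}z'$.
\end{lemma}

\begin{proof}
The backward orbit of each point other than a sink enters the interior of $N$. Call an arc \emph{good} if some backward iterate of it lies in a branch of $N$, transversely to the ties. By compactness there is a finite list of pairs $J,J'$ of disjoint good arcs such that each $O$ contains one of the pairs. It suffices to treat one pair.

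Choose leaves $\ell,\ell'\subset\HH$ of $\lambda$ and lifts of the members of $\mathcal B$, so that the geodesic determined by $\alpha(\ell)$ crosses $\ell'$. For large $l$, the arcs $A^{-l}J$ and $A^{-l}J'$ have the itineraries of very long segments of leaves of $\lambda^+$. Since $\lambda$ is minimal, suitable lifts of these arcs follow $\ell$ and $\ell'$ at uniformly bounded distance, along any prescribed segments. Since $\mathcal B$ is bounded, for some $l$ the arc $\alpha(A^{-l}J)$ must cross $A^{-l}J'$ for all $\alpha\in\mathcal B$. This crossing is forced by the positions of the ends of the two long arcs. It therefore persists when $A$ is replaced by a sufficiently close $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $a$ be the given curve, and let $\lambda,\lambda^*$ be the laminations of $\varphi=\rho(a)$. The stabiliser of $\{\lambda,\lambda^*\}$ in $\Map(S)$ is virtually cyclic, and a class fixing one of these laminations fixes the other \cite{McC}.

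First suppose that the image of $\rho$ preserves $\{\lambda,\lambda^*\}$. This includes the case where $B$ is a torus. Then the image is an extension $G_0\rtimes\mathbf Z$ or an amalgam $G_1*_{G_0}G_2$, with all $G_i$ finite. Finite groups are realised by Theorem~\ref{thm:ker}. Two realisations of $G_0$ are conjugate by an element of $\Diff_0(S)$, since its fixed set in Teichm\"uller space is connected. Hence the image is realised.

Otherwise, since $\pi_1(B)$ is generated by $a$ and the simple loops crossing it once, some such loop $b$ has image $\psi$ not preserving $\{\lambda,\lambda^*\}$. Replacing $a$ by $a^{-1}$ if necessary, we obtain \eqref{eq:generic}. Apply Proposition~\ref{prop:model}, and let $W'\subset W$ be a compact neighbourhood of the sinks.

Put $\lambda_0=\psi^{-1}\lambda$. Then $\rho(w)\lambda_0=\varphi^{-1}\lambda_0\neq\lambda_0$, so we can choose auxiliary generators by Proposition~\ref{prop:tight}. One of them, which we call $\alpha$, does not fix $\lambda$. Indeed, otherwise $\rho(w)=\varphi^{-1}\psi^{-1}\varphi\psi$ would fix $\lambda$ and $\lambda^*$. Then $\varphi$ would fix $\psi\lambda$ and $\psi\lambda^*$, contrary to the choice of $b$. Let $\beta$ be any auxiliary generator. We use the letters $\alpha,\beta$ also for representatives.

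\medskip
\noindent\emph{The system.} Let $T_0,n,s,X,X'$ be as in Proposition~\ref{prop:model}(i), with $n$ large. The geodesic $C$ in the class of $X$ is close to $\lambda_0$, and the geodesic $C'$ in the class of $X'$ represents $\rho(w)C$. Proposition~\ref{prop:tight} gives representatives of the auxiliary generators whose product along $w$ takes $C$ to $C'$.

For each component $D$ of $W$, choose a point $p_D$ in the cell of $C,C'$ corresponding to the cell of $X,X'$ that contains $D$. We can assume that the points $p_D$ and $\beta(p_D)$ are all distinct and avoid $C\cup C'$, after perturbing $\beta$ inside its cells if necessary. Assign to $D$ the cell containing $\beta(p_D)$. Rechoose $s,X,X'$ by Proposition~\ref{prop:model}(ii), so that this cell contains a disc $O_D$ of radius $\delta$.

By Lemma~\ref{lem:match} there is $\xi\in\Diff_0(S)$ taking $C,C'$ to $X,X'$. Using the freedom inside the cells, we make $\xi$ take a small disc around $p_D$ into $D$, and the image of this disc under $\beta$ onto $O_D$. Conjugate the representatives of all the auxiliary generators by $\xi$. We obtain a system with
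\begin{equation}\label{eq:port}
g(X)=X'\qquad\text{and}\qquad O_D\subset\beta(D)\ \text{ for each }D.
\end{equation}
All the diffeomorphisms in this system lie in a bounded family that does not depend on $T_0$ or $n$. Hence so does the error $e$, and the curve $sAX'$ is $K'$--straight for a uniform $K'$.

\medskip
\noindent\emph{The constants.} Choose $\eta$ by Lemma~\ref{lem:cross}, applied to the bounded family of possible representatives $\alpha$. Then choose $\eps$ by Proposition~\ref{prop:small}, and $\eps_0,j$ by Proposition~\ref{prop:contr}. Finally choose $T_0$ and a large $n$, and form the system above.

\medskip
\noindent\emph{Removing the error.} By \eqref{eq:port}, the error takes $AsX$ to $sAX'$, and both curves are $n$--adapted to $T_0$. Apply move (1) $n+j$ times. By Proposition~\ref{prop:contr} the error becomes $\eps$--small. The new $s$ maps $V$ into $A^{n+j-k}U$, which lies in $W'$ for large $n$. Proposition~\ref{prop:small} now replaces $A$ by a nearby $P$, so that the error is supported in $W$ and the new $s$ maps $W$ into $W$. The auxiliary generators have not changed.

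For each component $D$, Lemma~\ref{lem:cross} gives distinct $z,z'\in O_D$ with $\alpha P^{-l}z=P^{-l}z'$. By \eqref{eq:port}, the word $\beta^{-1}P^l\alpha P^{-l}\beta$ defines a path between the distinct points $\beta^{-1}z$ and $\beta^{-1}z'$ of $D$. Its other vertices are backward iterates of $z$ and $z'$. They lie outside $\overline W$, since $z,z'$ do and $P(\overline W)\subset W$. So this path is a chord, and $\rho$ is realised by Proposition~\ref{prop:chord}.
\end{proof}

\section{Examples and stabilisation}\label{sec:appl}

We close with the proofs of Corollary~\ref{cor:B} and Theorem~\ref{thm:C}. Over a sphere every $S$--bundle is trivial, so we assume that $B$ has positive genus.

\subsection{Atiyah--Kodaira and atoroidal bundles}

We recall the shape of the Atiyah--Kodaira construction \cite{At,Kod}, see also \cite{BCS}. One has a closed surface $Y_0$ of genus at least $2$, and finite covers $B\to Y\to Y_0$ of degree at least $2$. The total space is a cyclic cover of $B\times Y$, totally ramified over the set of pairs with the same image in $Y_0$. The monodromy along a loop in $B$ is a lift of the point-pushing map along its image in $Y_0$.

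\begin{proof}[Proof of Corollary~\ref{cor:B}]
Consider an Atiyah--Kodaira bundle. Pushing along a filling loop is pseudo-Anosov \cite{Kra}, and so are its lifts to the fibre. It therefore suffices to find a nonseparating curve on $B$ whose image fills $Y_0$.

The lifts of measured laminations from $Y_0$ form a proper closed subset of $\mathcal{PML}(B)$. Choose a uniquely ergodic filling lamination $\zeta$ outside this subset, and nonseparating curves $c_i\to\zeta$. If the image of $c_i$ does not fill, then $c_i$ is disjoint, up to isotopy, from the preimage of a curve on $Y_0$. If this happened for infinitely many $i$, a projective limit of these preimages would have zero intersection number with $\zeta$. It would then equal $\zeta$, which is a contradiction. So Theorem~\ref{thm:A} applies.

A bundle is atoroidal if its fundamental group contains no $\mathbf Z^2$. If the monodromy along a nonseparating curve is not pseudo-Anosov, then some power of it preserves a curve on $S$, and this gives a $\mathbf Z^2$ subgroup. So Theorem~\ref{thm:A} applies to atoroidal bundles as well.
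\end{proof}

\subsection{Adding handles}

\begin{lemma}\label{lem:conjsmall}
For each $\rho$ and each $\eps>0$, the images of the standard generators under some conjugate of $\rho$ have representatives for which the relator is $\eps$--small.
\end{lemma}

\begin{proof}
Cut $B$ into a standard polygon. The fixed set in $\mathcal{PML}(S)$ of a class that moves some curve is nowhere dense. So there is a pseudo-Anosov class $\varphi$ whose lamination $\lambda$ is not fixed by the image of any side, unless that image fixes every curve. Take a contracting pair $(A,N)$ for $\lambda^+=\lambda$, and let $\eps_0,j$ be given by Proposition~\ref{prop:contr}. Let $T_0\subset N$ be an $\eps_0$--dense curve, and let $C$ be the geodesic in the class of $A^{-n}T_0$.

Represent the side pairings as in the proof of Proposition~\ref{prop:tight}. If the curves at the two ends of a side coincide, apply Lemma~\ref{lem:match} to this curve and its image under a fixed class moving the relevant lamination. The relator then preserves $C$ and lies in a bounded family.

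For large $n$, the curves $C$ and $A^{-n}T_0$ cross the same ties of $N$ in the same order. After conjugating by a diffeomorphism preserving each tie, the relator preserves $A^{-n}T_0$, and it still lies in a bounded family. By Proposition~\ref{prop:contr}, a further conjugation by $A^{n+j}$ makes it $\eps$--small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose a graph $Z\subset S$ whose complement is a disc. Choose $A\in\Diff_0(S)$ with $Z\cap A^{-1}Z\cap A^{-2}Z=\emptyset$ and with a trap $W$ consisting of one disc, whose closure is disjoint from $Z$. The complement $V$ of a thin closed regular neighbourhood of $Z$ satisfies \eqref{eq:cover} and contains $\overline W$. Since $\overline V$ is a disc, some $s\in\Diff_0(S)$ maps it into $W$.

Represent the generators of the first added handle by $A,s$, and those of the second by $A^{-1},s^{-1}$. On the original surface use Lemma~\ref{lem:conjsmall}, and let $f$ be the resulting relator. Conjugating $\rho$ does not change the bundle. We obtain a system with $g=(sA)^{-1}As\,f$, whose error $\cj{As}{f}$ is as small as we like.

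Apply Proposition~\ref{prop:small}. The second handle is unaffected. Its generator $s^{-1}$ provides a chord, consisting of one edge between $s(x)$ and $x$, for any $x\in W$ not fixed by $s$. By Proposition~\ref{prop:chord} the new bundle is flat.

Finally, suppose that $\rho(\gamma)$ is pseudo-Anosov, and add one trivial handle. View the handle as a tube attached along two discs. Sliding one of its feet along $\gamma$ gives a homeomorphism of the new base. It takes a curve running once through the tube to a nonseparating simple closed curve with monodromy conjugate to $\rho(\gamma)^{\pm1}$. Hence Theorem~\ref{thm:A} applies.
\end{proof}

\end{document}
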